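# Cluster charts on quantum decorated character stacks in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct toric charts and flips on the quantum decorated character stacks of Jordan, Le, Schrader and Shapiro, for every connected reductive group and every value of $q$. For adjoint groups we identify them with the quantum cluster charts of Goncharov and Shen. On surfaces with marked points, we show that the global sections of the distinguished object form the quantum upper cluster algebra. It follows that in the absence of punctures every cluster seed is a chart. With punctures this is false, but for generic $q$ and surfaces with marked points it holds up to the Weyl group action.

## 1. Introduction

In this paper we compare two quantizations of the moduli of decorated local systems on a surface. Fix a connected reductive group $G$, a Borel subgroup $B$, and its Cartan quotient $T$. The first quantization is the ***quantum decorated character stack*** $\mathcal Z(\mathbb S)$ of Jordan, Le, Schrader and Shapiro [JLSS]. It is a category, obtained by integrating $\mathrm{Rep}_qG$ and $\mathrm{Rep}_qT$ over the regions of a decorated surface $\mathbb S$, and $\mathrm{Rep}_qB$ over the walls between them. The second, due to Fock, Goncharov and Shen [FG06, FG09, GS], is a family of quantum tori related by mutations. A proposal of Ben-Zvi, recorded in [JLSS], is that these tori are the coordinate rings of open charts on $\mathcal Z(\mathbb S)$.

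The main theorems of [JLSS] prove this for the tori attached to triangulations, when $G$ is $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ and $q$ is generic. Two recent papers go further. Brown, Gómez García, Jordan and Vancraeynest [BGJV], using the skein model of [BJ], describe localization along edges for every reductive group, and obtain the cluster structure for the triangle when $G=\mathrm{SL}_3$. Ishibashi and Oya [IO] study the algebras attached to polygons, for simple simply connected $G$ and generic $q$. They identify the localized algebra of the quadrilateral with a quantum cluster algebra, restrict its seeds to the triangle, and embed the algebras of larger polygons into quantum cluster algebras.

We extend the theorems of [JLSS] to all reductive groups and all $q$. We then consider the strongest form of the proposal, that *every* seed gives a chart. It turns out to be true without punctures and false in general.

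### 1.1. Charts and flips

Let $\mathbb S$ be a connected simple decorated surface. Thus $\mathbb S$ admits a triangulation, and each of its $k$ $T$-regions is either a marked point or a puncture. We place one gate in each $T$-region. Let $m$ be the number of marked points, $P$ the set of punctures, and $\Lambda\supset\Lambda_{ad}$ the weight and root lattices of $G$.

We work over $\mathbb A=\mathbb Z[q^{\pm1/N}]$, with $N$ sufficiently divisible, or over any commutative $\mathbb A$-algebra $\Bbbk$. This includes roots of unity and positive characteristic. The generic case is $\mathbb K=\mathbb C(q^{1/N})$.

As in [JLSS], a full subcategory is ***open*** if its inclusion has an exact left adjoint. A ***toric chart*** is an open subcategory, stable under the gates, on which the internal Hom from the distinguished object is an equivalence with the $\Lambda^k$-graded modules over a quantum torus. A ***labelled triangulation*** $\tau$ is a triangulation together with a choice, in each triangle, of an apex and of a reduced word for $w_0$. It is ***regular*** if it has no self-folded triangles.

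**Theorem 1.1.** *Let $G$ be any connected reductive group, and let $\Bbbk$ be arbitrary.*

1. *Every labelled triangulation $\tau$ determines a toric chart*
$$\mathcal Z(\tau)\subset\mathcal Z(\mathbb S),\qquad \mathcal Z(\tau)\simeq\zeta(\tau)\text{-mod}_{T^k}.$$
*If $G$ is semisimple and simply connected, the quantum torus $\zeta(\tau)$ is generated by quantizations of the Goncharov–Shen variables $A_j$ and of the $T$-monodromies at the punctures.*
2. *If $\tau$ and $\tau'$ differ by a flip, or by the label of one triangle, the transition functor is induced by a birational isomorphism between $\zeta(\tau)$ and $\zeta(\tau')$. This isomorphism is the composite of the quantum mutations (4.1) along the corresponding sequence of Goncharov and Shen.*

Let $\chi(\tau)\subset\zeta(\tau)$ be the part of degree zero at the punctures, and $\eta(\tau)$ the part of degree zero everywhere.

**Theorem 1.2.**

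1. *The category $\mathcal Z(\tau)$ is a direct sum of copies of $\eta(\tau)\text{-mod}$ indexed by $\Lambda/\Lambda_{ad}$. If $m\geq1$ or $G$ is adjoint, then $\mathcal Z(\tau)\simeq\chi(\tau)\text{-mod}_{T^m}$.*
2. *Let $G$ be adjoint. For regular $\tau$ there are isomorphisms $\chi(\tau)\cong\mathcal X^q_\tau$ with the quantum cluster charts on the Goncharov–Shen space $\mathcal P_{G,S}$. They intertwine the transition maps with the quantum cluster transformations.*

### 1.2. Global sections and the full atlas

In this subsection we exclude the once-punctured monogon, which has no regular triangulation. The regular triangulations define a single mutation class of quantum seeds. Let $\mathcal U(\mathbb S)$ be its upper cluster algebra, and $\overline{\mathcal U}(\mathbb S)$ the subalgebra in which the boundary variables are not inverted. Put $\Gamma(\mathbb S)=\underline{\mathrm{End}}_{T^k}(\mathrm{Dist}_{\mathbb S})$, and let $\Gamma(\mathbb S;\partial)$ be the same algebra on the open locus where the boundary edges are generic.

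**Theorem 1.3.** *Suppose that $m\geq1$. Over $\mathbb A$, and hence over $\mathbb K$, we have*
$$\Gamma(\mathbb S)=\overline{\mathcal U}(\mathbb S),\qquad \Gamma(\mathbb S;\partial)=\mathcal U(\mathbb S).$$
*In particular, for adjoint $G$ the part of $\Gamma(\mathbb S;\partial)$ of degree zero at the punctures is the quantum universally Laurent algebra $\mathbf L_q(\mathcal P_{G,S})$.*

For these surfaces, this answers the question on global sections raised in [JLSS, §1.5]. Classical counterparts are due to Shen [Sh] and to Ishibashi, Oya and Shen [IOS]. For $\mathrm{SL}_2$ without punctures, compare [Mu].

We say that a seed ***is a chart*** if its quantum torus is the algebra of a toric chart, compatibly with the maps from $\Gamma(\mathbb S)$.

**Theorem 1.4.** *Let $G$ be non-abelian.*

1. *If $\mathbb S$ has no punctures, then every seed is a chart, over every $\Bbbk$.*
2. *If $\mathbb S$ has a puncture and $k\geq2$, then there is a seed which is not a chart over any nonzero $\Bbbk$.*
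3. *Let $m\geq1$ and $\Bbbk=\mathbb K$. A seed is a chart whenever one of its cluster monomials has regular dominant degree at every puncture. Consequently, every seed is conjugate to a chart under the action of $W^P$.*

### 1.3. Outlook

Some cases remain open. We do not compute global sections when $m=0$. We do not decide whether all seeds are charts on a closed surface with a single puncture. We prove Theorem 1.4(3) only for generic $q$.

**Outline.** Section 2 recalls excision over $\mathbb A$. Section 3 describes localization along edges. Section 4 treats the triangle and the quadrilateral. Section 5 proves Theorems 1.1 and 1.2, and Section 6 proves Theorems 1.3 and 1.4. Section 7 gives two examples.

## 2. Decorated surfaces and excision

We use the terminology of [JLSS] for walls, gates and the polygons $\mathbb D_n$. An ***edge*** is an embedded digon, either internal or along the boundary. We write $\partial$ for the set of boundary edges.

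### 2.1. Coefficients

Fix a $W$-invariant rational form on $\Lambda$ with $(\alpha_i,\alpha_i)=2d_i$, where $d_i=1$ for the short roots of each simple factor. Put $\lambda^*=-w_0\lambda$. Let $G^{sc}$ be the simply connected cover of the derived group.

Let $\mathcal G,\mathcal B,\mathcal T$ be the categories of locally finite weight modules over Lusztig's divided power forms [Lu]. The Borel subalgebra contains the $F_i^{(a)}$. The braidings and half-braidings of [JLSS, §2] are defined over $\mathbb A$, and they determine $\mathcal Z(\mathbb S)$.

These are also the categories of comodules over $\mathcal O_q(G),\mathcal O_q(B),\mathcal O_q(T)$. Each of these Hopf algebras is a union of finite free subcoalgebras, so $\boxtimes$ corresponds to the product of groups. Call an object ***finite*** if it is free of finite rank over $\mathbb A$. Finite objects are dualizable and generate. A finite object of $\mathcal B$ is an iterated extension of characters $\mathbf 1_\mu$.

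Let $V_\lambda$ be the Weyl module, and put $\mathsf P_\lambda=V_\lambda\otimes\mathbf 1_{-\lambda}\in\mathcal B$. The standard presentation of $V_\lambda$ gives
$$\mathrm{Hom}_{\mathcal B}(\mathsf P_\lambda,M)=\{v\in M_0: F_i^{(a)}v=0\text{ for all }i\text{ and }a>\langle\lambda,\alpha_i^\vee\rangle\}.\tag{2.1}$$
The union of these spaces over $\lambda$ is the weight space $M_0$. The right adjoint $\mathrm{Ind}:\mathcal B\to\mathcal G$ of restriction sends $\mathbf 1_\lambda$ to $V_{\lambda^*}^\vee$ for dominant $\lambda$, and to zero otherwise.

Factorization homology commutes with base change, so $\mathcal Z_\Bbbk(\mathbb S)$ is the category of $\Bbbk$-module objects in $\mathcal Z_{\mathbb A}(\mathbb S)$. A toric chart over $\mathbb A$ therefore gives one over every $\Bbbk$, and we work over $\mathbb A$ unless stated otherwise. The ***classical limit*** is the base change to $\mathbb C$ with $q^{1/N}=1$. It recovers the quasi-coherent sheaves on the decorated character stack [JLSS, §1.2].

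### 2.2. Traces

By excision [AFT], gluing two boundary intervals replaces an $\mathcal A$-bimodule category $\mathcal M$ by its ***trace*** $\mathrm{Tr}_{\mathcal A}\mathcal M=\mathcal M\boxtimes_{\mathcal A\boxtimes\mathcal A^{op}}\mathcal A$. Let $\mathrm{tr}$ be the canonical functor from $\mathcal M$ to its trace, and $\mathrm{tr}^R$ its right adjoint.

**Lemma 2.1.** *Let $\mathcal A$ and $\mathcal M$ be Grothendieck categories, with $\mathcal A$ generated by a small rigid monoidal full subcategory $\mathcal A_0$. Then $\mathrm{Tr}_{\mathcal A}\mathcal M$ is the category of modules in $\mathcal M$ over the monad*
$$X\longmapsto\int^{a\in\mathcal A_0}a^\vee\triangleright X\triangleleft a.$$
*In particular it is Grothendieck, and $\mathrm{tr}^R$ is exact, conservative and cocontinuous. The trace of a bimodule functor commutes with $\mathrm{tr}$ and $\mathrm{tr}^R$. It is exact, or faithful, whenever the functor is.*

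*Proof.* By the Gabriel–Popescu theorem, $\mathcal A$ is a monoidal localization of the presheaf category $\widehat{\mathcal A}_0$. The balanced functors out of $\mathcal M$ are the same for both, so the two traces agree. Rigidity identifies $\widehat{\mathcal A}_0$, as a bimodule, with the modules over the algebra $\int^a a^\vee\boxtimes a$. The first claim now follows from [BBJ, Theorem 4.12]. The others hold because the monad is cocontinuous and commutes with bimodule functors. ∎

The polygon $\mathbb D_n$ is glued from $n$ copies of the basic disk $\mathbb D_B$ along $G$-intervals, and a simple surface is glued from triangles along digons. Hence all our categories are Grothendieck. They are generated by the disk insertions of finite objects, and these insertions are compact.

### 2.3. Sections

Write $\mathcal O=\mathrm{Dist}_{\mathbb S}$. For $\lambda\in\Lambda^k$, the ***line bundle*** $\mathcal O(\lambda)$ is obtained by inserting characters through the gates. Put
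$$\Gamma(X)=\bigoplus_\lambda\mathrm{Hom}(\mathcal O(-\lambda),X).$$
This is a graded right module over $\Gamma(\mathbb S)=\Gamma(\mathcal O)$.

A surface with a marked point has a ***cut system***. By this we mean a family of disjoint arcs, avoiding the gates, which cuts $\mathbb S$ into $\mathbb D_k$. For each puncture, one arc runs from a boundary edge to that puncture and crosses its wall once. The other arcs lie in the $G$-region.

Let $\mathsf P_n(\lambda)\to\mathcal O(\lambda)$ be obtained by inserting $\mathsf P_{2n\rho}\to\mathbf 1$ on every wall.

**Lemma 2.2.** *Suppose that every component of the surface has a marked point.*

1. *If $\Gamma(X)=0$, then $X=0$.*
2. *Given an epimorphism $X\to X'$ and a map $\mathcal O(\lambda)\to X'$, the composite $\mathsf P_n(\lambda)\to X'$ lifts to $X$ for large $n$.*

*Proof.* Both claims hold in $\mathcal B^{\boxtimes k}$, the second by (2.1). A cut system presents $\mathcal Z(\mathbb S)$ as an iterated trace of $\mathcal B^{\boxtimes k}$. Now apply Lemma 2.1. ∎

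**Definition 2.3.** Let $R$ be an algebra graded by a lattice $\Theta$. Given a map of lattices $d:\Xi\to\Theta$ and a normalized $2$-cocycle on $\Xi$ with values in $\mathbb A^\times$, the ***regrading*** of $R$ is $\bigoplus_{\xi\in\Xi}R_{d(\xi)}$, with multiplication twisted by the cocycle.

Regrading preserves intersections, and it sends twisted group algebras of lattices to algebras of the same kind. It does not change commutation with an element placed in degree zero. If the action of the gates is pulled back along a tensor functor $\mathrm{Vect}_\Xi\to\mathrm{Vect}_\Theta$, the algebra of sections is regraded. The basic example is the opening of extra gates in a contractible $T$-region [JLSS, §3.4].

## 3. Monadic reconstruction and localization along edges

### 3.1. Polygons

Put $C_n=\Gamma(\mathbb D_n)$ and $F=\bigoplus_\lambda\mathrm{Ind}\,\mathbf 1_\lambda\subset\mathcal O_q(G)$.

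**Proposition 3.1.** *Let $X\in\mathcal Z(\mathbb D_n)$ be obtained by inserting finite objects $M_1,\dots,M_n$ on the walls. Then*
$$\mathrm{Hom}(\mathcal O,X)=(\mathrm{Ind}M_1\otimes\cdots\otimes\mathrm{Ind}M_n)^G.$$
*In particular, $C_n$ is the algebra of invariants in the braided tensor power $F^{\otimes n}$. The algebra of a disjoint union of polygons is the tensor product of their algebras.*

*Proof.* The categories $\mathcal Z(\mathbb D_n)$ and $\mathcal G$ arise from $\mathcal B^{\boxtimes n}$ and $\mathcal G^{\boxtimes n}$ by the same gluings. By the tensor identity, restriction and induction commute with the resulting monads, so they induce an adjunction on the traces.

Each $\mathrm{Ind}M_a$ is the kernel of a map of free modules. It is therefore projective, since $\mathbb A$ has global dimension two. Hence induction commutes with exterior products of finite objects, and the right adjoint sends $X$ to $\bigotimes_a\mathrm{Ind}M_a$. The multiplication is the braided one, as in [JLSS, §3.6]. The same argument applies to disjoint unions. ∎

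By functoriality, rotations of $\mathbb D_n$ act on $C_n$. The algebra of a subpolygon is the part of $C_n$ of degree zero at the omitted vertices. Let $f$ and $g$ have degrees $\lambda$ and $\mu$, and be supported on the vertices $1,\dots,a$ and $a,\dots,n,1$ respectively. Then
$$fg=q^{\pm((\lambda_1,\mu_1)-(\lambda_a,\mu_a))}gf.\tag{3.1}$$
This holds because invariants braid trivially and $F$ is braided commutative up to $q^{(\lambda,\mu)}$; see also [IO, Theorem 3].

The algebra $C_n$ for $G$ is a regrading of the one for $G^{sc}$, with $\Xi=\{\lambda\in\Lambda^n:\sum\lambda_a\in\Lambda_{ad}\}$.

**Lemma 3.2.** *The homogeneous pieces of $C_n$ are finitely generated projective modules. The classical limit of $C_n$ is the ring of $G$-invariant functions of $n$ decorated flags. For every prime element $\varpi\in\mathbb A$, the ring $C_n/\varpi$ is a domain.*

*Proof.* Each piece is the kernel of a map between finite free modules. It is thus projective and saturated. Its rank is the classical tensor product multiplicity, which gives the second claim.

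For the last claim we may assume $G=G^{sc}$. We have $C_n/\varpi\subset F^{\otimes n}/\varpi$. Filter $F^{\otimes n}$ by $\sum_a a\,\mathrm{ht}(\mu_a)$, where $\mu_a$ is the weight in the $a$-th factor. Only the Cartan part of the $R$-matrix survives in the associated graded algebra, which is therefore a cocycle twist of the ordinary tensor power. By the result of [OQY] quoted in Theorem 4.2, $\mathcal O_q(G)/\varpi$ embeds in a graded quantum torus. Hence so does this associated graded algebra modulo $\varpi$. ∎

In particular, $C_2$ has a basis of elements $D^\lambda$ of degree $(\lambda,\lambda^*)$, for dominant $\lambda$. It is commutative by (3.1). By Lemma 3.2, $D^\lambda D^\mu$ is a unit multiple of $D^{\lambda+\mu}$.

### 3.2. The digon

From now on $\mathcal A=\mathcal Z(\mathbb D_2)$. Put $L^\lambda=\mathcal O(\lambda,\lambda^*)$, and abbreviate $D^{2\rho}:\mathbf 1\to L^{2\rho}$ to $D:\mathbf 1\to L$. For a Grothendieck $\mathcal A$-module category $\mathcal M$, let $\mathcal M^\circ$ consist of the objects $X$ for which $D\triangleright X$ is invertible. All the $D^\lambda$ then act invertibly.

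**Lemma 3.3.** *The subcategory $\mathcal M^\circ$ is open, with restriction functor $X\mapsto\operatorname{colim}_nL^{\otimes n}\triangleright X$. The inclusion and the restriction are cocontinuous module functors. The localization $\mathcal A\to\mathcal A^\circ$ is monoidal.*

*Proof.* For a line bundle $\ell\in\mathcal A$, both $D\otimes\ell$ and $\ell\otimes D$ generate the rank one module $\mathrm{Hom}(\ell,L\otimes\ell)$. So they agree up to isomorphism. Taking $\ell=L^{\otimes n}$ shows that the stated colimit is a localization onto $\mathcal M^\circ$. It is exact and cocontinuous, because $L$ is invertible and filtered colimits are exact. Taking general $\ell$ shows that $\mathcal M^\circ$ is stable under line bundles.

A short exact sequence of finite objects on either wall acts on $\mathcal M$ by short exact sequences. Indeed, the action is right exact, and left exactness follows by duality. Since $\mathcal M^\circ$ is closed under extensions and colimits, it is stable under all of $\mathcal A$. By duality, the restriction is a module functor too.

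Finally, put $E=\operatorname{colim}L^{\otimes n}$. We have shown that $E\otimes\mathcal A$ is a two-sided ideal, and by symmetry so is $\mathcal A\otimes E$. Hence these ideals coincide, and the localization is monoidal. ∎

The next result is an integral counterpart, for the category of [JLSS], of the generic invertibility theorem of [BGJV].

**Proposition 3.4.** *Insertion in either $T$-region gives a monoidal equivalence $\mathcal T\simeq\mathcal A^\circ$. Under it, insertion on the adjacent wall is the tensor functor of restriction $\mathcal B\to\mathcal T$.*

*Proof.* For finite $M$ on that wall, Proposition 3.1 gives
$$\mathrm{Hom}_{\mathcal A}(\mathbf 1,M\otimes L^\lambda)=\mathrm{Hom}_{\mathcal G}(V_\lambda,\mathrm{Ind}(M\otimes\mathbf 1_\lambda))=\mathrm{Hom}_{\mathcal B}(\mathsf P_\lambda,M).\tag{3.2}$$
By Yoneda's lemma, composition with $D^\mu$ is induced by a map $\mathsf P_{\lambda+\mu}\to\mathsf P_\lambda$. The case $M=\mathbf 1$ shows that this is a unit multiple of the standard map. Passing to the colimit, we get $\mathrm{Hom}_{\mathcal A^\circ}(\mathbf 1_\mu,M)=M_\mu$, naturally in $M$.

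The evaluation map $\bigoplus_\mu M_\mu\otimes\mathbf 1_\mu\to M$ is invertible in $\mathcal A^\circ$ when $M$ is a character. By exactness it is invertible for all finite $M$. The same holds on the other wall, whose characters are identified with those of the first by the $D^\lambda$. Thus the $\mathbf 1_\mu$ generate $\mathcal A^\circ$, and by Gabriel–Popescu $\mathcal T\to\mathcal A^\circ$ is an exact localization.

A nonzero kernel would contain $\mathbf 1_\mu\otimes\mathbb A/\mathfrak m$ for some maximal ideal $\mathfrak m$. A power of $D$ would then vanish over $\mathbb A/\mathfrak m$. This contradicts (3.2), which holds over any field with the same proof.

It remains to identify the tensor structure. It is a natural weight-preserving automorphism of $M\otimes M'$, which we normalize to be trivial on characters. By (2.1), it is determined by its values on products of generators of the modules $\mathsf P_\lambda\otimes\mathbf 1_\mu$. Such a product spans its weight space, which maps isomorphically onto a product of characters. So the automorphism is trivial. ∎

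### 3.3. Cutting along edges

**Definition 3.5.** Let $\Pi$ be a set of disjoint edges. The category $\mathcal Z(\mathbb S;\Pi)$ is the localization of $\mathcal Z(\mathbb S)$ that inverts the insertion of $D$ along each edge of $\Pi$, with arbitrary objects inserted elsewhere. We write $\Gamma(\mathbb S;\Pi)$ for its algebra of sections.

Localizations commute with $\boxtimes$ and with traces. So this category can be computed from any decomposition of $\mathbb S$ whose pieces contain the edges.

Let $\mathbb S_\Pi$ be the surface cut along the internal edges $\Pi_{int}\subset\Pi$, and call its $T$-regions ***corners***. A set $\Pi'\supset\Pi$ is also regarded as a set of edges of $\mathbb S_\Pi$, each cut edge contributing its two sides.

**Proposition 3.6.**

1. *The subcategory $\mathcal Z(\mathbb S;\Pi)$ is open, and its inclusion is cocontinuous.*
2. *Call a homogeneous element of $\Gamma(\mathbb S)$ a denominator if it is invertible in $\Gamma(\mathbb S;\Pi)$. Every homogeneous element of $\Gamma(\mathbb S;\Pi)$ comes from $\Gamma(\mathbb S)$ after multiplication by a denominator on either prescribed side. A homogeneous element of $\Gamma(X)$ which restricts to zero is killed by a denominator.*
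3. *There is a regrading $\mathrm{gl}_\Pi$, with $\Xi=\Lambda^k\oplus\Lambda^{\Pi_{int}}$, such that for all $\Pi'\supset\Pi$,*
$$\Gamma(\mathbb S;\Pi')=\mathrm{gl}_\Pi\,\Gamma(\mathbb S_\Pi;\Pi').$$
*It sends graded rings of fractions of these algebras to graded rings of fractions.*
4. *If $\Pi$ contains $\partial$ and meets every puncture, then $\mathcal Z(\mathbb S;\Pi)\simeq\Gamma(\mathbb S;\Pi)\text{-mod}_{T^k}$.*

*Proof.* We have $\mathcal Z(\mathbb S;\Pi)=\mathrm{Tr}\,\mathcal Z(\mathbb S_\Pi;\Pi)$, so (1) follows from Lemmas 2.1 and 3.3.

Let $j^*$ and $j_*$ be the restriction and the inclusion. Let $\mathbf L$ be the product of the copies of $L$ on all the relevant edges of $\mathbb S_\Pi$. The functors $j^*$ and $j_*$ commute with $\mathrm{tr}$ and $\mathrm{tr}^R$. Hence, for a line bundle $\ell$ on $\mathbb S_\Pi$,
$$j_*j^*\mathrm{tr}\,\ell=\operatorname{colim}\mathrm{tr}(\mathbf L^n\triangleright\ell),\qquad \mathrm{Hom}(\mathrm{tr}\,\ell,j_*j^*X)=\operatorname{colim}\mathrm{Hom}(\mathrm{tr}(\mathbf L^{-n}\triangleright\ell),X).$$
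The objects $\mathrm{tr}(\mathbf L^{\pm n}\triangleright\ell)$ are line bundles, and the transition maps are denominators. This proves (2).

By Proposition 3.4, the monad attached to a cut edge is now $X\mapsto\bigoplus_\mu\mathbf 1_{-\mu}\triangleright X\triangleleft\mathbf 1_\mu$. Thus $\Gamma(\mathbb S;\Pi')$ is the algebra of sections on $\mathbb S_\Pi$ for an action of $\Xi$ through gates in the corners. It is therefore a regrading.

Modulo $d(\Xi)$ and the degrees of the units $D^\lambda$, a weight can be moved across either end of a cut edge, and can be cancelled at a gate. So any denominator can be multiplied by a unit to bring its degree into $d(\Xi)$. This proves (3).

In (4), every wall of $\mathbb S_\Pi$ is adjacent to a localized edge. The maps $\mathsf P_n(\lambda)\to\mathcal O(\lambda)$ therefore split, by Proposition 3.4. By Lemma 2.2, the line bundles are compact projective generators of $\mathcal Z(\mathbb S_\Pi;\Pi)$. By Lemma 2.1, the same holds in the trace. ∎

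The following is an integral form of the quantum Wilson line of Ishibashi and Oya [IO, Theorem 4]. We write $D_{ab}$ for the element $D$ on the edge $ab$.

**Proposition 3.7.** *Let $G=G^{sc}$. Then $C_4[D_{12}^{-1},D_{34}^{-1}]$ is a regrading of $\mathcal O_q(G)$ along a surjection $\Lambda^4\to\Lambda^2$. Classically, this identification is the Wilson line between the sides $12$ and $34$.*

*Let $x\in\mathcal O_q(G)$ be a generalized minor. If $D_{12}^\lambda D_{34}^\mu x$ is regular in the classical limit, then it lies in $C_4$.*

*Proof.* The quadrilateral is glued from the digons $12$ and $34$ along a $G$-interval. Hence $\mathcal Z(\mathbb D_4;\{12,34\})=\mathcal T\boxtimes_{\mathcal G}\mathcal T$, with $\mathcal G$ acting by restriction. By Lemma 2.1, its algebra of sections for the two outer actions of $\mathcal T$ is $\int^VV^\vee\otimes V=\mathcal O_q(G)$. The four gates act through these two actions, which gives the regrading. Classically this is the identity $BT\times_{BG}BT=T\backslash G/T$.

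The minor $x$ is represented by a pair of extremal vectors, one for each digon. By (2.1) and (3.2), an extremal vector of weight $\gamma$ becomes a morphism of $\mathcal A$ after multiplication by $D^\lambda$ exactly when $\langle\lambda,\alpha_i^\vee\rangle\geq\max(0,\langle\gamma,\alpha_i^\vee\rangle)$ for all $i$. This condition does not depend on $q$. Classically, the conditions for the two vectors are also necessary for the regularity of their pairing, because each vector spans its representation as its pair of flags varies. ∎

## 4. Cluster charts on the triangle and the quadrilateral

### 4.1. Quantum seeds

A ***quantum torus*** $\mathbf T$ is a twisted group algebra of a lattice $M$ whose commutators are powers of $q^{1/N}$. Its units are called ***monomials***. We write $:\!xy\!:$ for the Weyl-ordered product of two monomials.

**Definition 4.1.** A ***seed*** consists of a quantum torus $\mathbf T$, linearly independent homomorphisms $\nu_j:M\to\mathbb Z$ with mutable or frozen indices $j$, and a monomial $Y_j$ for each mutable $j$. We require that
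$$Y_jx=q_j^{2\nu_j(x)}xY_j$$
for all monomials $x$, where $q_j$ is a fixed positive power of $q$.

In a seed of [BZ], $\nu_j$ is the exponent of the cluster variable $A_j$, and $Y_j$ is the ratio of the two exchange monomials. Define an automorphism $\theta_j$ of $\operatorname{Frac}\mathbf T$ on monomials by
$$\theta_j(x)=\begin{cases}x\prod_{a=1}^r(1+q_j^{2a-1}Y_j)^{-1}&\text{if }\nu_j(x)=r\geq0,\\[2pt] x\prod_{a=1}^r(1+q_j^{1-2a}Y_j)&\text{if }\nu_j(x)=-r\leq0.\end{cases}\tag{4.1}$$
The ***mutation*** at $j$ has torus $\theta_j(\mathbf T)$, with $Y_j'=Y_j^{-1}$ and $\nu_j'\theta_j=-\nu_j$. For $l\neq j$ it has
$$Y_l'=\theta_j\big(:\!Y_lY_j^{[\nu_j(Y_l)]_+}\!:\big),\qquad\nu_l'\theta_j=\nu_l+[-\nu_l(Y_j)]_+\,\nu_j.$$
An element of $\mathbf T$ lies in $\theta_j(\mathbf T)$ if and only if, for every $r>0$, its component with $\nu_j=-r$ lies in
$$\prod_{a=1}^r(1+q_j^{2a-1}Y_j)\,\mathbf T.\tag{4.2}$$

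Put $\mathcal U=\mathbf T\cap\bigcap_j\theta_j(\mathbf T)$. Let $\overline{\mathcal U}\subset\mathcal U$ consist of the elements whose monomials have $\nu_l\geq0$ for all frozen $l$. We use three facts.

**(S1)** The algebras $\mathcal U$ and $\overline{\mathcal U}$ are invariant under mutation. For $\mathcal U$ this is [BZ, Theorem 5.1]. To reduce to the setting of [BZ], enlarge $M$ by a finite index so that the $\nu_j$ form part of a dual basis, and rescale the generators after adjoining roots of units. For $\overline{\mathcal U}$, note that mutation at $j\neq l$ preserves the valuation defined by $\nu_l$.

**(S2)** Call a monomial with $\nu_j\geq0$ for all mutable $j$ a ***cluster monomial***. Cluster monomials lie in $\mathcal U$, and $\mathbf T$ is the two-sided ring of fractions of $\mathcal U$ obtained by inverting them.

**(S3)** Let $\tilde\theta_j$ be defined using $cY_j$, where $c$ is a power of $q^{1/N}$. If $\theta_j(x)\in\tilde\theta_j(\mathbf T)$ for some monomial with $\nu_j(x)<0$, then $c=1$. Indeed, the two polynomials in (4.2) must have the same roots.

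If a seed is graded and the $Y_j$ have degree zero, then all these constructions commute with regrading.

**Theorem 4.2** (Oya–Qin–Yakimov [OQY, Theorem A]). *Let $G$ be simple and simply connected. For every Berenstein–Zelevinsky seed of generalized minors attached to a reduced word for $(w_0,w_0)$, we have $\mathcal O_q(G)=\overline{\mathcal U}$ over $\mathbb Z[q^{\pm1/2}]$.*

### 4.2. Recollections on the classical cluster structure

We use the following results of Goncharov and Shen [GS]. The variables $A_j$ are functions for the group $G^{sc}$, and the $X_j$ are functions for the adjoint group. The use of twisted local systems in [GS] affects only the signs of the $A_j$, which play no role here.

**(G1)** A labelled triangle carries a seed. Its frozen variables are the $D^{\omega_i}$ on the three sides. Each mutable variable has degree $(\omega_i^*,\gamma_+,\gamma_-^*)$, with the apex listed first. Here $\gamma\in W\omega_i$, and $\gamma=\gamma_+-\gamma_-$ is its decomposition into dominant weights with disjoint supports. These degrees are distinct, and the space of invariants in each is one-dimensional.

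For each $i$, the variables of degree $\omega_i$ at the apex form an oriented path in the quiver, joining the two sides at the apex. There are no other arrows among them.

**(G2)** The seeds of the triangles amalgamate to a seed for every regular labelled triangulation, with exchange matrix $\varepsilon$. The $X_j$ are coordinates on $\mathcal P_{G,S}$, and gluing multiplies the coordinates of types $i$ and $i^*$ on the two sides of an edge. If $j$ or $l$ is mutable, the exponent of $A_j$ in $X_l$ is $\varepsilon_{lj}$. The quantum torus $\mathcal X_\tau^q$ has relations $X_jX_l=q_j^{2\varepsilon_{lj}}X_lX_j$. We normalize $q$ so that $q_j=q^{d_i}$ for a vertex of type $i$.

**(G3)** A change of label, or a flip, is realized by mutations in the interior of the triangle or quadrilateral concerned. The same mutations relate the amalgamated seeds of regular triangulations. Any two regular triangulations are joined by flips through regular ones [LF, §6].

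We also use the comparison with double Bruhat cells [IOS, IO].

**(G4)** For a suitable reduced word, the Wilson line pulls the seed of [BFZ] on $G$ back to the seed of a labelled triangulation of $\mathbb D_4$. Up to signs and monomials in the variables on $12$ and $34$, the minors become the remaining $A_j$. The frozen minors correspond to the sides $23$ and $41$, and the exchange ratios become the $X_j$.

Reversing the orientation of surfaces inverts all the $X_j$. We choose the orientation so that the elements $Y_j$ of Theorem 4.2, transported by Proposition 3.7, specialize to the $X_j$.

### 4.3. The local charts

Let $G=G^{sc}$. The classical limit of $C_n$ is then a unique factorization domain, and the $A_j$ of a triangulation are pairwise non-associate primes in it. Indeed, in a factorization of a variable of degree $(\omega_i^*,\gamma_+,\gamma_-^*)$, one factor has degree zero at the apex. That factor is some $D^\lambda$, and $\lambda=0$ because $\gamma_+$ and $\gamma_-$ have disjoint supports. The edge variables are prime for degree reasons as well.

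**Lemma 4.3.** *Let $u,s_1,\dots,s_r\in C_n$ be homogeneous, with classical limits having no common factor. Suppose that $u$ is divisible by no prime of $\mathbb A$. If $x$ lies in a skew field containing $C_n$, and $xu$ and all $s_ix$ lie in $C_n$, then $x\in C_n$.*

*Proof.* By Lemma 3.2, the module $E=C_n/C_nu$ is torsion-free over $\mathbb A$. Left multiplication by the $s_i$ defines a map $E\to E^r$, which is injective in the classical limit by unique factorization. The graded pieces of $E$ become finite free over the discrete valuation ring $\mathbb A_{(q^{1/N}-1)}$. Hence the map is itself injective. It kills the class of $xu$, so $xu\in C_nu$. ∎

**Theorem 4.4.** *Let $n=3$ or $4$. Every labelled triangulation $\tau$ of $\mathbb D_n$ determines a seed $\mathbf s(\tau)$ quantizing that of [GS], with $C_n=\overline{\mathcal U}$. Its variables $A_j$ generate the corresponding rank one pieces of $C_n$. The mutation sequences of (G3) carry these seeds to one another.*

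*Proof.* By taking tensor products we may assume that $G$ is simple. We begin with $n=4$ and, following [IO], transport the seed of Theorem 4.2 along the Wilson line. Adjoin the frozen variables on $12$ and $34$, and rescale the minors as in (G4). By Proposition 3.7 the resulting variables lie in $C_4$. Theorem 4.2 becomes
$$C_4[D_{12}^{-1},D_{34}^{-1}]=\{x\in\mathcal U:\nu_l\geq0\text{ on }x\text{ for all }l\text{ on }23\text{ and }41\}.\tag{4.3}$$

Let $x\in\overline{\mathcal U}$. Then $xu\in C_4$ for a monomial $u$ in the initial mutable variables. By (4.3), $sx\in C_4$ for a monomial $s$ in $D_{12}$ and $D_{34}$. Lemma 4.3 gives $x\in C_4$. In particular, all quantum cluster variables lie in $C_4$.

For any $\tau$, apply a mutation sequence which classically leads to the seed of $\tau$. Its variables lie in the rank one pieces described in (G1). They are units in a torus containing $C_4$, so no prime of $\mathbb A$ divides them. Hence they generate those pieces. The torus therefore depends only on $\tau$, and by (S3) so do the $Y_j$.

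It follows that rotation permutes these clusters. Rotating (4.3) gives $\nu_l\geq0$ on $C_4$ for the other two sides. Thus $C_4=\overline{\mathcal U}$.

For $n=3$, take $\tau$ with diagonal $13$, and let $f\in C_4$ be supported on the triangle $123$. If $j$ is interior to the triangle $134$, then $Y_j$ is a ratio of two elements of that triangle of equal degree. By (3.1) it commutes with $f$, so $A_j$ does not occur in $f$. The variables on $34$ and $41$ occur with nonnegative exponents, and $f$ has degree zero at the vertex $4$. So they do not occur either.

Thus $C_3$ is the intersection of $C_4$ with the torus of the triangle $123$. It contains the algebra $\overline{\mathcal U}$ of that triangle. Conversely, its elements satisfy all the conditions defining $\overline{\mathcal U}$, those on the side $13$ being obtained by rotation. The mutation sequences are inherited from the quadrilateral. By (S3), the seed does not depend on the quadrilateral chosen. ∎

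Write $\mathbf T_\tau$ for the torus of $\mathbf s(\tau)$. For general $G$, we obtain seeds with $C_n=\overline{\mathcal U}$ by regrading. The torus $\mathbf T_\tau$ is then obtained from $C_n$ by inverting suitable powers of the $A_j$.

## 5. Charts and flips via excision

### 5.1. Charts from triangulations

Let $\tau$ be a labelled triangulation of $\mathbb S$, and let $\Delta\supset\partial$ be its set of edges. We define
$$\zeta(\tau)=\mathrm{gl}_\Delta\Big(\bigotimes_{t}\mathbf T_t\Big),$$
where $t$ runs over the labelled triangles.

*Proof of Theorem 1.1(1).* By Proposition 3.6, $\mathcal Z(\mathbb S;\Delta)$ is open and is the category of graded modules over $\Gamma(\mathbb S;\Delta)$. By the same proposition and Theorem 4.4, $\zeta(\tau)$ is a two-sided ring of fractions of this algebra. Its graded modules therefore form an open subcategory $\mathcal Z(\tau)$.

As a regrading of a quantum torus, $\zeta(\tau)$ is a twisted group algebra of a lattice. Its commutators are units of $\mathbb A$ with classical limit $1$, so they are powers of $q^{1/N}$.

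The classical limit of $\zeta(\tau)$ is the ring of functions on the locus $\prod A_j\neq0$ of the framed stack. For $G=G^{sc}$, a point of this locus amounts to the configurations in the triangles, with matching edge variables, together with the $T$-monodromies $\alpha_p$. So the $A_j$ and the $\alpha_p^{\omega_i}$ form a basis of the lattice. ∎

The subcategory $\mathcal Z(\tau)$ is defined by inverting morphisms inserted in the triangles. It therefore depends only on the isotopy class of $\tau$, regardless of the gates.

**Remark 5.1.** Let $(\mathbb S^+,\tau^+)$ be obtained from $(\mathbb S,\tau)$ by attaching triangulated polygons along boundary edges. The inclusion induces compatible maps $\Gamma(\mathbb S)\to\Gamma(\mathbb S^+)$ and $\zeta(\tau)\hookrightarrow\zeta(\tau^+)$. In the gluing formula they are $x\mapsto x\otimes1$. Classically they are pullback along the map forgetting the new flags.

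### 5.2. Flips

*Proof of Theorem 1.1(2).* First let $\mathbb S=\mathbb D_4$. By Remark 5.1, the elements inverted in forming $\mathbf T_\tau$ are units of $\zeta(\tau)$. We obtain a homomorphism of quantum tori $\mathbf T_\tau\to\zeta(\tau)$. Classically both describe the locus $\prod A_j\neq0$. The homomorphism is thus bijective on lattices, and so it is an isomorphism.

In general, let $\Pi$ be the set of edges common to $\tau$ and $\tau'$. Let $Q$ be the component of $\mathbb S_\Pi$ on which they differ. Gluing in two stages gives
$$\zeta(\tau)=\mathrm{gl}_\Pi\Big(\mathbf T_{\tau|Q}\otimes\bigotimes_{t\not\subset Q}\mathbf T_t\Big),\tag{5.1}$$
and likewise for $\tau'$. Both tori are rings of fractions of $R=\Gamma(\mathbb S;\Pi)$. Both charts lie in $\mathcal Z(\mathbb S;\Pi)\simeq R\text{-mod}_{T^k}$, so the transition functor is $-\otimes_R\zeta(\tau')$.

By Theorem 4.4, the two tori on $Q$ are related by the required mutations. The $Y_j$ involved have degree zero, so these mutations commute with $\mathrm{gl}_\Pi$. ∎

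Now let $\tau$ be regular. For a monomial $x\in\zeta(\tau)$, let $\nu_j(x)$ be the exponent of $A_j$ in its classical limit, pulled back to $G^{sc}$. These functionals are independent, since powers of the $A_j$ are defined for $G$.

If $j$ lies on an internal edge, let $Q_j$ be the quadrilateral with that diagonal. Otherwise let $Q_j$ be the triangle containing $j$. Let $\Pi_j$ be the set of internal edges other than the diagonal of $Q_j$. For mutable $j$, define $Y_j\in\zeta(\tau)$ by transporting the element $Y_j$ of $Q_j$ through (5.1).

**Proposition 5.2.** *These data form a seed $\mathbf s(\tau)$, and $\Gamma(\mathbb S)$ maps into its algebra $\overline{\mathcal U}$. The mutation sequences of (G3) carry the seeds of regular triangulations to one another.*

*Proof.* Classical gluing changes the variables of $Q_j$ only by monodromies and by variables on the cut edges. So $\nu_j$ agrees with the functional $\nu_j$ of $Q_j$, and we obtain a seed. The map from $\Gamma(\mathbb S)$ factors through $\Gamma(\mathbb S;\Pi_j)$. By Proposition 3.6(3) and Theorem 4.4, the elements of this algebra satisfy the condition at $j$ in the definition of $\overline{\mathcal U}$.

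Let $j$ be mutable. Then $\Gamma(\mathbb S;\Pi_j)$ contains an element $\theta_j(x)$ with $\nu_j(x)<0$, namely a power of the mutated variable of $Q_j$ times a unit. Its units have $\nu_j=0$, by (4.2). After clearing denominators, we find such an element in the image of $\Gamma(\mathbb S)$.

Now apply a sequence from (G3) to $\mathbf s(\tau)$. The result has torus $\zeta(\tau')$, by Theorem 1.1(2), and it has the same classical limit as $\mathbf s(\tau')$. The two seeds can thus differ only by powers of $q^{1/N}$ in the $Y_j$. By (S1), both upper algebras contain the image of $\Gamma(\mathbb S)$. Applying (S3) to the element found above shows that the seeds are equal. ∎

This defines the mutation class and the algebras $\mathcal U(\mathbb S)$ and $\overline{\mathcal U}(\mathbb S)$ of the introduction. The identifications between the fraction fields are canonical, because each is generated by the image of $\Gamma(\mathbb S)$.

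### 5.3. Comparison with the Goncharov–Shen quantization

Attach each contractible corner of $\mathbb S_\Pi$ to the boundary edge that follows it. Classically, the framing at the corner becomes a pinning of that edge.

**Lemma 5.3.** *In degree zero at the punctures, $\mathrm{gl}_\Pi(R)$ is the subalgebra of $R$ in which the two corners attached to each cut edge have degrees of the form $(\mu,\mu^*)$.*

*Proof.* In the monad $\bigoplus_\mu\mathbf 1_{-\mu}\triangleright(-)\triangleleft\mathbf 1_\mu$, use the elements $D^\lambda$ to move one character to the other end of the digon. Each contractible corner is then acted on by exactly one cut edge or gate. So $d$ is injective, with the stated image. The cocycle is a product, over the cut edges, of one cocycle on $\Lambda$ which does not depend on the surface.

Gluing two digons gives a digon, and $C_2$ is commutative. Hence this cocycle is symmetric, and so it is a coboundary. ∎

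*Proof of Theorem 1.2.* The stabilizer of a generic triple of flags is the center of $G$. So the kernel of the action of $T^k$ on the classical chart is the diagonal center. The degrees of the monomials of $\zeta(\tau)$ are therefore exactly the $\lambda$ with $\sum\lambda_a\in\Lambda_{ad}$. Multiplication by monomials identifies the corresponding graded pieces of any module, and (1) follows.

Let $G$ be adjoint. The lattice of $\chi(\tau)$ has the classical $X_j$ as a basis, and on lattices the embedding of Lemma 5.3 is amalgamation.

We first compute the commutators of the coordinates on one side of a labelled triangle $t$. Let $\delta_{ii'}(t)$ be the difference between their actual commutation exponent and the one prescribed by $\varepsilon$. Glue a second triangle $t'$ along this side. The products of the coordinates are multiples of the $Y_j$ on the diagonal, and these have the prescribed commutators. Hence
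$$\delta_{ii'}(t)+\delta_{i^*i'^*}(t')=0.$$
Take $t'$ to be the image of $t$ under the diagram automorphism $*$. The two terms are then equal, so $\delta=0$.

Now form $\mathbb S^\sharp$ by attaching a fixed labelled triangle to each boundary edge of $\mathbb S$. In these triangles, fix monomial lifts $X_j^{ext}$ of the coordinates on the attached sides. Every index $j$ of $\mathbb S$ is mutable in $\mathbb S^\sharp$. Using Lemma 5.3, define $X_j\in\chi(\tau)$ by
$$Y_j^\sharp=X_j\otimes X_j^{ext},$$
where $X_j^{ext}=1$ if $j$ is mutable in $\mathbb S$.

The $Y_j^\sharp$ and the $X_j^{ext}$ have the prescribed commutators, hence so do the $X_j$. This gives $\chi(\tau)\cong\mathcal X_\tau^q$. The mutations of (G3) fix the $X_j^{ext}$. So Proposition 5.2 for $\mathbb S^\sharp$ shows that all the $X_j$ transform by quantum cluster mutation. ∎

## 6. Global sections and the full atlas

### 6.1. Sections of the distinguished object

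For polygons we use a version of the coprimality argument of [BFZ]. For other surfaces we add generic flags, so that the surface can be cut into a polygon, and then descend.

**Proposition 6.1.** *For every $n\geq3$ we have $C_n=\overline{\mathcal U}(\mathbb D_n)$.*

*Proof.* We may assume $G=G^{sc}$. Since $C_n$ is a domain, Propositions 3.6(2) and 5.2 embed it in $\overline{\mathcal U}$. By Theorem 4.4 and Remark 5.1, it contains the variables $A_j$ of a triangulation and their single mutations $A_j'$.

Let $x\in\overline{\mathcal U}$. Then $xu\in C_n$ for a monomial $u$ in the mutable $A_j$. For each mutable $j$, we also have $s_jx\in C_n$ for a monomial $s_j$ in $A_j'$ and the $A_l$ with $l\neq j$. Classically, $A_j'/A_j$ is not Laurent in the mutated cluster, so the prime $A_j$ does not divide $s_j$. Lemma 4.3 now gives $x\in C_n$. ∎

*Proof of Theorem 1.3.* Choose a cut system. It presents $\mathbb S$ as a polygon with $r$ strips attached, each a copy of $\mathbb D_G$ or $\mathbb D_B$. Widen each strip to a digon, by adding a new marked point at each end of its arc that lies on a boundary edge. Let $\mathbb S^+$ be the resulting surface, and $\Pi$ its set of $r$ new edges.

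We claim that the functor
$$\pi^*:\mathcal Z(\mathbb S)\longrightarrow\mathcal Z(\mathbb S^+;\Pi)$$
is faithful. By Proposition 3.4, it is obtained by iterated traces from the restriction functor
$$\mathcal B^{\boxtimes k}\boxtimes\mathcal G^{\boxtimes(r-|P|)}\boxtimes\mathcal B^{\boxtimes|P|}\longrightarrow\mathcal B^{\boxtimes k}\boxtimes\mathcal T^{\boxtimes r}.$$
This functor is faithful, so the claim follows from Lemma 2.1.

The edges $\Pi$ cut $\mathbb S^+$ into a polygon. The fan at an old marked point triangulates this polygon, and it gives a regular triangulation of $\mathbb S^+$, since every puncture receives a diagonal. By Propositions 3.6(3) and 6.1, $\Gamma(\mathbb S^+;\Pi)$ is the subalgebra of the corresponding torus defined by the conditions for $\overline{\mathcal U}$ at the indices not on $\Pi$. In particular it is a domain, and
$$\overline{\mathcal U}(\mathbb S^+)\subset\Gamma(\mathbb S^+;\Pi).\tag{6.1}$$

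On the other hand, a regular triangulation $\tau$ of $\mathbb S$ extends to one of $\mathbb S^+$ as in Remark 5.1. Faithfulness of $\pi^*$ now shows that $\Gamma(\mathbb S)\to\zeta(\tau)$ is injective. Moreover,
$$\overline{\mathcal U}(\mathbb S)\subset\overline{\mathcal U}(\mathbb S^+).\tag{6.2}$$
Indeed, the conditions at the old mutable indices are unchanged. At all other indices, the elements of $\overline{\mathcal U}(\mathbb S)$ have $\nu_j\geq0$.

Let $x\in\overline{\mathcal U}(\mathbb S)$ be homogeneous. By Proposition 3.6, $sx=y$ for some homogeneous $s,y\in\Gamma(\mathbb S)$ with $s\neq0$. Regard $s$ and $y$ as maps of line bundles with a common target. By (6.1) and (6.2), $\pi^*y$ factors through $\pi^*s$. As $\pi^*$ is faithful, the composite of $y$ with the projection to $\operatorname{coker}s$ vanishes.

Since $\Gamma(\mathbb S)$ is a domain, $\Gamma(\ker s)=0$. So $s$ is a monomorphism, by Lemma 2.2(1). Hence $y$ factors through $s$, which means that $x\in\Gamma(\mathbb S)$.

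Inverting the boundary elements $D$ gives $\Gamma(\mathbb S;\partial)=\mathcal U(\mathbb S)$. Sections commute with flat base change, because line bundles are compact. The last assertion follows from Theorem 1.2. ∎

*Proof of Theorem 1.4(1).* By Proposition 3.6(4) and Theorem 1.3, the open subcategory $\mathcal Z(\mathbb S;\partial)$ is $\mathcal U(\mathbb S)\text{-mod}_{T^k}$. By (S2), the torus of every seed is an Ore localization of $\mathcal U(\mathbb S)$. ∎

### 6.2. A seed which is not a chart

*Proof of Theorem 1.4(2).* Fix a puncture $p$. Choose a regular triangulation in which $p$ is the center of a digon made of two triangles. To obtain one, triangulate the surface with $p$ forgotten and open one edge into a digon, using the folded edge if that surface is a punctured monogon. The punctured digon and the thrice-punctured sphere already have this form. Take $p$ as the apex of both triangles, and let $e$ be a side of the digon.

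Fix a simple root $\alpha_i$, and put $h(x)=\langle\deg_px,\alpha_i^\vee\rangle$. By (G1), the variables of degree $\omega_i$ at $p$ form an oriented cycle $I$, and $h=\sum_{j\in I}\nu_j$ on monomials. If $|I|=2$, the two arrows cancel.

If $|I|\geq3$, mutate at some $j\in I$. By the mutation formulas, $I\setminus\{j\}$ becomes an oriented cycle, and $h$ is the sum of the new functionals along it. Continue until $I=\{a,b\}$, and then mutate at both $a$ and $b$. In the resulting seed $\mathbf s$, the elements $Y_a$ and $Y_b$ commute, and $h=-\nu_a-\nu_b$.

Let $x\in\Gamma(\mathbb S)$ be homogeneous with $h(x)>0$. Each of its monomials has $\nu_a<0$ or $\nu_b<0$. By (4.2), its image lies in the right ideal
$$J=(1+q_aY_a)\mathbf T_{\mathbf s}+(1+q_bY_b)\mathbf T_{\mathbf s}.$$
This ideal is proper over every nonzero $\Bbbk$, because $\mathbf T_{\mathbf s}$ is free over $\mathbb A[Y_a^{\pm1},Y_b^{\pm1}]$.

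Now insert the epimorphism $V_{2\rho}\otimes\mathbf 1_{-2\rho}\to\mathbf 1$ on the wall of $p$, and slide $V_{2\rho}$ to the edge $e$. In $\mathcal Z(\mathbb S;\{e\})$ it splits into characters at an end of $e$. After clearing denominators, we obtain a map
$$(x_1,\dots,x_r):\bigoplus_l\mathcal O(-\lambda_l)\longrightarrow\mathcal O$$
in $\mathcal Z(\mathbb S)$ whose cokernel $X$ restricts to zero on $\mathcal Z(\mathbb S;\{e\})$. Denominators for $e$ have $\nu_j=0$ along the original cycle. So they have $h=0$ and are units of $\mathbf T_{\mathbf s}$. In particular $h(x_l)=2$ for all $l$.

By Proposition 3.6(2), the epimorphism $\mathcal O\to X$ is killed by a denominator. If $\mathbf s$ were a chart, $X$ would therefore restrict to zero on it. But its restriction would be $\mathbf T_{\mathbf s}/\sum_lx_l\mathbf T_{\mathbf s}$, which surjects onto $\mathbf T_{\mathbf s}/J\neq0$. ∎

### 6.3. Dominant seeds

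In this subsection we work over $\mathbb K$ and assume $m\geq1$. The argument adapts the splitting by central characters in the localization theorem of Beilinson and Bernstein [BB].

Each puncture is surrounded by an annulus with category $\mathrm{Tr}_{\mathcal B}\mathcal B$. For finite $V\in\mathcal G$, the half-braiding of $V$ defines an endomorphism $z_V$ of $\mathrm{tr}\,M$, natural in $M\in\mathcal B$. Likewise, the half-braiding of $\mathbf 1_\mu\in\mathcal T$ defines the monodromy $\alpha^\mu$. The latter comes from the $T$-annulus along the boundary circle, so it commutes with all morphisms of $\mathcal Z(\mathbb S)$. Thus $\mathcal Z(\mathbb S)$ is linear over $\mathbb K[T^P]$.

On $\mathrm{tr}\,\mathbf 1_\gamma$, Lemma 2.1 expresses both endomorphisms as traces in $\mathcal O_q(B)$. The two half-braidings act on vectors of weight $\mu$ by inverse scalars $q^{\pm(\mu,\gamma)}$. Hence
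$$z_V=\operatorname{ch}_V(\alpha\,\mathsf q^\gamma)\quad\text{on }\mathrm{tr}\,\mathbf 1_\gamma,\tag{6.3}$$
where $\mathsf q^\gamma\in T(\mathbb K)$ is the point $\mu\mapsto q^{\pm2(\mu,\gamma)}$. The sign is fixed and will not matter.

**Lemma 6.2.** *Let $t\in T^P(\overline{\mathbb K})$ and $\lambda\in\Lambda^k$. Suppose that $t_p\mathsf q^{-\lambda_p}$ is not $W$-conjugate to $t_p\mathsf q^{-\lambda_p-\beta}$, for any puncture $p$ and any nonzero sum $\beta$ of positive roots. Let $X\to X'$ be an epimorphism in $\mathcal Z(\mathbb S;\partial)$, and let $y\in\Gamma(X')$ have degree $\lambda$. Then $fy$ lifts to $\Gamma(X)$ for some $f\in\mathbb K[T^P]$ with $f(t)\neq0$.*

*Proof.* By Lemma 2.2(2), it suffices to split each map $\mathsf P_n(-\lambda)\to\mathcal O(-\lambda)$ up to such a factor $f$. On the walls of marked points it splits by Proposition 3.4.

On the wall of $p$, the kernel of $\mathsf P_{2n\rho}\otimes\mathbf 1_{-\lambda_p}\to\mathbf 1_{-\lambda_p}$ has a finite filtration with quotients $\mathbf 1_{-\lambda_p-\beta}$. For each quotient, choose $V$ whose character separates the two points in the hypothesis. Consider the product of the endomorphisms
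$$z_V-\operatorname{ch}_V(\alpha\,\mathsf q^{-\lambda_p-\beta}),$$
taken in the order of the filtration. By (6.3), it kills the image of the kernel, so it factors through $\mathrm{tr}\,\mathbf 1_{-\lambda_p}$. On this quotient it acts by a function of $\alpha$ which does not vanish at $t_p$. Taking the product over all $p$ gives $f$. ∎

*Proof of Theorem 1.4(3).* Let $s$ be a cluster monomial of $\mathbf s$ whose degree at every puncture is regular dominant. By Theorem 1.3, it lies in $\Gamma(\mathbb S;\partial)=\mathcal U$. Consider the functor
$$\Phi:\mathcal Z(\mathbb S;\partial)\longrightarrow\mathbf T_{\mathbf s}\text{-mod}_{T^k},\qquad X\longmapsto\Gamma(X)\otimes_{\mathcal U}\mathbf T_{\mathbf s}.$$
It is left exact by (S2), and it preserves filtered colimits. We show that it preserves epimorphisms.

Let $X\to X'$ be an epimorphism, and let $y\in\Gamma(X')$ be homogeneous. The ideals
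$$J_n=\{f\in\mathbb K[T^P]:fys^n\text{ lifts to }\Gamma(X)\}$$
increase with $n$. Fix $t$, and put $\lambda=\deg(ys^n)$. If the hypothesis of Lemma 6.2 fails, then for some $p$, some $\beta$ and some $w\neq1$,
$$t_p/w(t_p)=\mathsf q^{\lambda_p-w\lambda_p+\beta}.$$
Since $\deg_ps$ is regular dominant, the height of the exponent tends to infinity with $n$, uniformly in $\beta$. The map $\gamma\mapsto\mathsf q^\gamma$ is injective on $\Lambda_{ad}$, so this is impossible for large $n$. Thus $\bigcup J_n$ lies in no maximal ideal, and some $ys^n$ lifts.

Hence $\Phi$ is exact and cocontinuous. Its right adjoint satisfies $\Gamma(\Phi^RM)=M$, so the counit is the isomorphism $M\otimes_{\mathcal U}\mathbf T_{\mathbf s}\to M$. Therefore $\Phi^R$ is fully faithful, and $\mathbf s$ is a chart.

For the last claim we use the result of [GS] that $W^P$ acts by cluster transformations. The reflection $s_i$ at $p$ rescales the decoration by $\alpha_i^\vee(\mathcal W_{p,i})$, where the potential $\mathcal W_{p,i}$ has degree $-\alpha_i$ at $p$. So $W^P$ acts on the degrees of cluster variables in the standard way.

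In any seed, the degrees of the cluster variables at a given puncture span $\Lambda_{ad}\otimes\mathbb Q$. This holds for a triangulation and is preserved by mutation. A generic cluster monomial thus has regular degree at every puncture, and an element of $W^P$ makes all these degrees dominant. ∎

## 7. Examples

### 7.1. The triangle for $\mathrm{SL}_3$

There are six frozen variables and one mutable variable, of degree $(\omega_1,\omega_1,\omega_1)$. Mutation replaces it by the variable of degree $(\omega_2,\omega_2,\omega_2)$. The two seeds correspond to the two reduced words, and each is invariant under rotation. We obtain two toric charts on $\mathcal Z(\mathbb D_3)$ over $\mathbb A$. This is the case studied skein-theoretically in [BGJV].

### 7.2. The punctured digon for $\mathrm{SL}_2$

In the notation of [JLSS, §1.4], the boundary variables are $Z_a,Z_c$, and the arcs to the puncture give $Z_b,Z_d$. The two mutations commute, and produce variables $Z_b^*,Z_d^*$ of degree $-1$ at the puncture. By Theorem 1.3, these are global sections. There are four seeds, with mutable variables
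$$(Z_b,Z_d),\qquad(Z_b,Z_d^*),\qquad(Z_b^*,Z_d),\qquad(Z_b^*,Z_d^*).$$
The first three tori are those of the three triangulations, two of which are self-folded. The fourth belongs to the triangulation with both arcs tagged at the puncture, and is one of the special charts left aside in [JLSS, §1.5]. It is Weyl conjugate to the first. It is also the seed constructed in Section 6.2, so it is not a chart of $\mathcal Z(\mathbb S)$.
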